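\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{situation}[theorem]{Situation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\spec}{Spec}

\begin{document}

\title{Semistable reduction and Poincar\'e duality for rigid surfaces}
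\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove semistable reduction for all quasicompact smooth rigid surfaces in every positive residue characteristic, and deduce an integral Poincar\'e duality for the proper ones over $p$-adic fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Goal}
A smooth proper curve over a discretely valued field acquires, after a finite extension, a regular model whose special fiber is reduced with normal crossings. In residue characteristic zero the same holds in every dimension \cite{KKMS}: one resolves an arbitrary model, extracts a root of the uniformizer, and is left with toric singularities. In residue characteristic $p$ this fails, because a $p$-th root of the uniformizer creates singularities that are not toric. Resolution of singularities, known for arithmetic threefolds \cite{CP}, therefore does not settle even the case of surfaces.

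Integral $p$-adic Hodge theory takes such a model as its input. Tang \cite{Tang} proves Poincar\'e duality for the prismatic cohomology of a proper smooth formal scheme $\X$ of dimension $d$. For the $\Ainf$-cohomology of \cite{BMS}, it reads
\begin{equation}\label{dual}
\RG_{\Ainf}(\X)^\vee\cong\RG_{\Ainf}(\X)\{d\}[2d].
\end{equation}
\v{C}esnavi\v{c}ius and Koshikawa \cite{CK} extend the cohomology theory to semistable $\X$. To apply it to a given rigid space, one must first know that a semistable model exists.

This paper constructs these models for all quasicompact smooth surfaces, algebraic or not, proper or not, and for every $p$.

\subsection{Results}
The classical form of our result is the following.

\begin{theorem}[Theorem \ref{ss}]
Let $K$ be a complete discretely valued field of residue characteristic $p>0$, and let $X$ be a quasicompact quasiseparated smooth rigid surface over $K$. After a finite extension of $K$, any given formal model of $X$ is dominated by a strictly semistable formal model of $X$.
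\end{theorem}

The generic fiber is not changed. In dimension at least two, the general published results that we know of replace it by an alteration (de Jong \cite{dJ}) or by an \'etale cover (Hartl \cite{Hartl}, Temkin \cite{TemAlt}).

Over a field that is not discretely valued one cannot expect semistable models, but Temkin \cite{TemMet} expects log smooth ones to exist; see also \cite{ALPT}. We prove this for surfaces over algebraically closed fields of residue characteristic $p$. Call a model \emph{toroidal} if it is Zariski locally \'etale over a normal toric scheme (Definition \ref{toroidal}).

\begin{theorem}[Theorem \ref{main}]
Let $C$ be a complete algebraically closed nonarchimedean field of residue characteristic $p>0$. Every quasicompact admissible formal $\O_C$-scheme with smooth two-dimensional generic fiber has a toroidal modification.
\end{theorem}

The proof has three steps.

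First, we make a model toroidal at the generic points of curves in its special fiber. There the surface looks like a curve over the Gauss valued field $C(z)$. We may not extend this field, so semistable reduction for curves does not suffice. The key point is a henselian rationality theorem over such a field (Proposition \ref{disc}). Kuhlmann \cite{KuhII} and Temkin \cite{TemSt} prove theorems of this kind over tame and deeply ramified fields. Our field has imperfect residue field, and additive polynomials then cause the difficulties found in \cite{KuhEl}. We overcome them by bounding pole orders on the residue curve.

Second, we show that having a toroidal modification is a Zariski local property (Proposition \ref{patch}). This is the step that removes any need for a global fibration, a polarization, or algebraicity.

Third, we map a small piece of the surface to a disc, and show that there can be no minimal subdisc over which the theorem fails.

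As a consequence, the analog of (\ref{dual}) is available for every proper surface.

\begin{theorem}[Theorem \ref{pd}]
Let $X$ be a smooth proper rigid surface over a $p$-adic field. After a finite extension, $X$ has a proper strictly semistable model $\X$, and the cup product gives a Frobenius equivariant isomorphism
$$\RG_{\Ainf}(\X)^\vee\cong\RG_{\Ainf}(\X)\{2\}[4].$$
\end{theorem}

\begin{remark}
We do not treat dimension three or higher. Our modifications are proper, but we do not show that they are projective. Nor do we show that $\RG_{\Ainf}(\X)$ is independent of $\X$.
\end{remark}

\subsection{Conventions}
Throughout, $C$ is a complete algebraically closed nontrivially valued field, with valuation ring $\O$, maximal ideal $\m$, and residue field $k$ of characteristic $p>0$. Write $\nu\colon C^\times\to\Gamma\subseteq\R$ for the valuation, scaled so that $1\in\Gamma$, and fix a homomorphic section $\gamma\mapsto\pi^\gamma$.
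\begin{itemize}
\item A \emph{model} is a flat $\O$-scheme of finite type, or a quasicompact admissible formal $\O$-scheme, whose generic fiber is smooth of pure dimension two.
\item \emph{Points} and \emph{components} of a model are those of its special fiber. A \emph{curve point} is a point whose closure has dimension one.
\item Base changes are taken modulo torsion, and analytic spaces are Berkovich spaces.
\end{itemize}

\subsection{Acknowledgements}
Several ideas are borrowed. Both patching arguments are modeled on Zariski's \cite{Zar}. The use of Hasse derivatives in \S\ref{imm} goes back to Kaplansky \cite{Kap}, and the reduction of an additive relation to an anisotropic one is familiar from Tits's theory of wound unipotent groups. The passage to a thin annulus in \S\ref{ann} is a form of the gluing of composite valuations in \cite{TemSt} and \cite{NS}.

\section{Toroidal models}

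In this section $C$ is arbitrary.

\subsection{Reminders on models}
We use the following standard facts.
\begin{enumerate}
\item[(F1)] Let $A$ be a flat $\O$-algebra (topologically) of finite type with $A[1/\pi]$ normal. Then $A$ is (topologically) of finite presentation, its normalization is finite, and it is normal if and only if $A/\m A$ is reduced. See \cite[3.4.7]{RG}, \cite[\S6.4.3]{BGR}, \cite[\S3.5]{TemSt}.
\item[(F2)] A finitely generated valued extension of $C$ for which Abhyankar's inequality is an equality is defectless. Its residue field and value group are finitely generated over those of $C$ \cite{KuhI}.
\item[(F3)] On a smooth analytic curve over an algebraically closed field, every point of type 1 or 4 has an open disc as a neighborhood \cite[\S3.6]{Ber}.
\item[(F4)] A local domain that contains a normal domain $\Lambda$, and is essentially of finite type and unramified over it, is essentially \'etale over it. Indeed, it is a quotient of an essentially \'etale local $\Lambda$-algebra, which is a domain algebraic over $\Lambda$.
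\end{enumerate}

\begin{definition}[Modifications]
The \emph{modifications} form the smallest class of morphisms of models that contains the admissible blowups, is closed under composition, and is Zariski local on the target.
\end{definition}

A proper morphism of models that is an isomorphism on generic fibers is an admissible blowup exactly when it has a relatively ample line bundle that is trivial on the generic fiber. In particular, normalizations are modifications. A scheme model and its completion have the same modifications, since they have the same open ideals.

\begin{definition}[Toroidal models]\label{toroidal}
A \emph{toric algebra} is an $\O$-subalgebra $A$ of $C[T_1^{\pm1},\ldots,T_r^{\pm1}]$, generated by finitely many monomials $\pi^\gamma T^m$, such that $A[1/\pi]$ is the whole ring. A \emph{chart} of a model is an \'etale map from a Zariski open subset to $\spec A[u_1,\ldots,u_{2-r}]$, or to its completion, where $A$ is a normal toric algebra. A model is \emph{toroidal} at a point if it has a chart there. It is \emph{resolvable} if it has a modification that is toroidal at every point.
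\end{definition}

Charts can be approximated modulo $\pi$, so these notions are insensitive to completion.

View $\pi^\gamma T^m$ as the affine function $\gamma+\langle m,-\rangle$ on $\R^r$. The normalization of a toric algebra is the toric algebra $A_\Delta$ spanned by the monomials that are nonnegative on a polytope $\Delta$. Vertices of $\Delta$ correspond to components, and edges to \emph{double curves}. A two-dimensional $\Delta$ corresponds to a closed point, which we call a \emph{corner}.

\begin{lemma}\label{perm}
Call an ideal on a toroidal model \emph{permissible} if every point has a chart in which it is generated by a nonempty finite set of monomials and some of the $u_i$. The normalized blowup of a permissible ideal is toroidal.
\end{lemma}

\begin{proof}
Let $g_j$ be the monomials, and let $i$ run through the indices of the chosen coordinates. The $g_1$-chart of the blowup is a polynomial ring over the toric algebra $A[g_j/g_1]_j$. The $u_i$-chart is a polynomial ring over the toric algebra $A[u_i,g_j/u_i]_j$. Normalization commutes with smooth base change.
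\end{proof}

\subsection{Curve points}
A \emph{Gauss field} is a finite unramified extension $B$ of the completion of $C(z)$ for the Gauss norm. By (F2), and since $\Gamma$ is divisible, every finite extension of $B$ has an orthonormal basis containing $1$.

Let $x$ be a toroidal curve point. There are two possibilities.
\begin{itemize}
\item It is \emph{regular}: the special fiber is regular at $x$. Any lift $z$ of a separating element of $\kappa(x)/k$ and any lift $u$ of a uniformizer then give a chart $\O[z,u]$. This also shows that every regular curve point of a special fiber is toroidal.
\item It is a \emph{node of width $a$}: there is a chart $\O[z,u,v]/(uv-\pi^a)$ with $u(x)=v(x)=0$.
\end{itemize}
Accordingly, the tube of $x$ is an open disc or an open annulus, with coordinate $u$, over the Gauss field $B$ with residue field $\kappa(x)$.

An analytic point is \emph{divisorial} if its residue field has transcendence degree two over $k$. We identify the components of a normal model with the divisorial points that they define.

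\begin{lemma}\label{dom}
Let $\Y,\Y'$ be normal modifications of $\X$, and let $x\in\X$ be a curve point. If every component of $\Y'$ centered at $x$ is a component of $\Y$, then $\Y$ dominates $\Y'$ over a neighborhood of $x$.
\end{lemma}

\begin{proof}
Consider the normalization of $\Y\times_\X\Y'$. Any of its components centered at $x$ is a component of $\Y$ or of $\Y'$, hence of $\Y$. So its projection to $\Y$ is finite over a neighborhood of $x$, and is an isomorphism there by normality.
\end{proof}

\begin{definition}[Elementary blowups]
An \emph{elementary blowup} at a toroidal curve point $x$ is the blowup of $(u,\pi^b)$ in a neighborhood of $x$. Here $u$ is as above and $b\in\Gamma$ is positive, with $b<a$ in the case of a node.
\end{definition}

The result is toroidal over $x$. Its fiber over $x$ is a projective line over $\kappa(x)$ with coordinate $u/\pi^b$.

\begin{proposition}\label{fact}
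Let $x$ be a toroidal curve point of $\X$.
\begin{enumerate}
\item Finitely many divisorial points centered at $x$ all become components after a finite sequence of elementary blowups over $x$. The composite can be taken to be the blowup of an ideal supported on the closure of $x$.
\item Let $\Y\to\X$ be proper, an isomorphism on generic fibers, and toroidal at all points over $x$. Over a neighborhood of $x$, it is a composite of elementary blowups.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) It suffices to treat one point $\eta$. If $x$ is a node, blow up $(u,\pi^b)$ with $b=\nu_\eta(u)$. Then $\eta$ is the new component or is centered at a regular point of it.

Suppose $x$ is regular. Then $\eta$ is the image of the Gauss point of a disc, with center $\alpha$ algebraic over $B$ and radius $r$. Thus $|u-c|_\eta=\max(|\alpha-c|,r)$ for $c\in B$. Using an orthonormal basis of $B(\alpha)$, we see that this attains its minimum at some $c$. Replace $u$ by an element of $\O_{\X,x}$ congruent to $u-c$ modulo high powers of $\pi$ and $u$. The minimum is now attained at $0$, and we call such a $u$ \emph{optimal} for $\eta$.

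Blow up $(u,\pi^b)$ with $b=\nu_\eta(u)$. By optimality, the center of $\eta$ on the new line is not $\kappa(x)$-rational. So $\eta$ is the new component, or is centered at a regular point with strictly larger residue field. The residue field of $\eta$ is finitely generated, so this can happen only finitely often.

For the last assertion, at nodes blow up $(u,v,\pi^{\min(b,a-b)})$ instead. This amounts to one or two elementary blowups, including the one we need. All centers now lie over the closure of $x$, and we conclude by \cite[5.1.4]{RG}.

(2) Suppose the map is not an isomorphism near $x$, so that its fiber over $x$ is a connected curve. Let $E$ be a component through $x$; for a node, take the one on which $u\ne0$. The strict transform of $E$ meets an exceptional component $\eta$ at a node $x_1$ with $\kappa(x_1)=\kappa(x)$. Let $(\mu_s)_{s\in[0,a_1]}$ be the skeleton of $x_1$, running from $E$ to $\eta$.

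If $x$ is regular, choose $u$ optimal for $\eta$. Put $b=\nu_\eta(u)$, and let $\X'$ be the blowup of $(u,\pi^b)$, with new component $\eta'$. By Lemma \ref{dom} and induction on the number of exceptional components, it suffices to prove $\eta=\eta'$.

Let $s_0$ be the least $s$ with $\nu_{\mu_s}(u)=b$. Every point of the tube with $\nu(u)=b$, other than $\eta'$, has a neighborhood on which $\nu(u)=b$. Hence $\mu_{s_0}=\eta'$, and we need $s_0=a_1$.

If $x$ is a node, then $u$ is invertible on the tube of $x_1$. So $\nu_{\mu_s}(u)$ is linear in $s$, and $s_0=a_1$.

Suppose $x$ is regular and $s_0<a_1$. For $s\in(s_0,a_1]$, the center of $\mu_s$ on $\X'$ is a closed point of the fiber over $x$. Tubes of such points are open, so the center is independent of $s$. For $s=a_1$ it is not $\kappa(x)$-rational. For $s<a_1$ it is, since $\kappa(x)$ is algebraically closed in the residue field of $\mu_s$. This is a contradiction.
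\end{proof}

\section{Uniformization at curve points}

Throughout this section we are in the following situation.

\begin{situation}\label{big}
The field $C$ is spherically complete and $\Gamma=\R$.
\end{situation}

\subsection{Immediate extensions of Gauss fields}\label{imm}
Let $B$ be a Gauss field with residue field $\kappa$, and let $H/B$ be an immediate extension. For $f\in H$ let $\rho(f)$ be its distance to $B$. If this distance is nonzero, it is not attained. Put
$$\M=\{f\in H\mid\rho(f)\le1\}/\{f\in H\mid\rho(f)<1\},$$
a $\kappa$-vector space.

Fix a nonzero $\varpi\in\m$ dividing $p$, and a real number $R>1$ with $R|\varpi|<1$. Each class in $\M$ has a representative $f$ with $|f|^p\le R$. On such representatives, $f\mapsto f^p$ is additive up to elements of norm less than $1$. It therefore induces a Frobenius semilinear operator $\tau$ on $\M$. So $\M$ is a left module over the twisted polynomial ring $\kappa\{\tau\}$.

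\begin{lemma}\label{aniso}
Suppose that nonzero $f,g\in\M$ satisfy
$$\sum_{i\le m}a_i\tau^if+\sum_{j\le n}b_j\tau^jg=0,$$
with $a_i,b_j\in\kappa$, $a_mb_n\ne0$, and $m\ge n$. Then $a_m/b_n\in\kappa^{p^n}$.
\end{lemma}

\begin{proof}
Suppose not, so that $n\ge1$. Put $q=p^m$, $q'=p^n$, and $\Theta(x,y)=a_mx^q+b_ny^{q'}$. Since $a_m$ and $b_n$ are linearly independent over $\kappa^{q'}$, there are additive maps $\lambda,\lambda'\colon\kappa\to\kappa$ with
$$\lambda(c^q\xi)=c\lambda(\xi),\quad\lambda'(c^{q'}\xi)=c\lambda'(\xi),\quad\lambda(\Theta(x,y))=x,\quad\lambda'(\Theta(x,y))=y.$$

Choose a coefficient field $k\subseteq\O/\varpi$. As $B$ is unramified over the completion of $C(z)$, its valuation ring satisfies $B^\circ/\varpi\cong\kappa\otimes_k\O/\varpi$. This gives
\begin{equation}\label{tens}
\{b\in B\mid|b|\le R\}/\{b\mid|b|<1\}\cong\kappa\otimes_kJ,\qquad J=\{c\in C\mid|c|\le R\}/\m.
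\end{equation}
Lift $a_i\otimes1$ and $b_j\otimes1$ to $B^\circ$, and put $\Phi(X,Y)=\sum a_iX^{p^i}+\sum b_jY^{p^j}$. Choose representatives with $|f|^q,|g|^{q'}\le R$. The relation gives $\theta\in B$ with $|\Phi(f,g)-\theta|<1$.

Let $S$ be the smooth projective curve with function field $\kappa$. Take an effective divisor $D$ on $S$ so large that:
\begin{itemize}
\item $\lambda$ and $\lambda'$ map the sheaf $\O_S$ into $\O_S(D)$, which is possible as Frobenius is finite;
\item all $a_i,b_j$ lie in $H^0(D)$;
\item $\theta\in H^0(D)\otimes J$ under (\ref{tens}).
\end{itemize}
Put $\Lambda=H^0(2qD)$, $L=H^0(3D)$, and $L'=H^0((2q/q'+1)D)$. Applying $\lambda$ and $\lambda'$ gives
\begin{equation}\label{top}
\Theta(x,y)\in\Lambda\implies(x,y)\in L\times L'.
\end{equation}
Since $1+3q/p\le2q$, we also have
\begin{equation}\label{low}
a_iL^{p^i}\subseteq\Lambda\quad(i<m),\qquad b_j(L')^{p^j}\subseteq\Lambda\quad(j<n).
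\end{equation}

Let $L_C\subseteq B$ be the $C$-span of lifts of the elements $e\otimes1$, for $e$ in a basis of $L$, and define $L'_C$ similarly. These spaces are finite dimensional, hence spherically complete. So $f$ and $g$ have best approximations $c\in L_C$ and $c'\in L'_C$. Put
$$r=|\pi^\gamma|=\max(|f-c|^q,|g-c'|^{q'}).$$
Then $1<r\le R$, because the distances $\rho(f)=\rho(g)=1$ are not attained.

Let $x,y\in\kappa$ be the residues of $(f-c)/\pi^{\gamma/q}$ and $(g-c')/\pi^{\gamma/q'}$. They are not both zero. Up to an element of norm less than $1$, we have
$$\Phi(f-c,g-c')=\theta-\Phi(c,c').$$
Divide by $\pi^\gamma$ and take residues. The left side gives $\Theta(x,y)$. By (\ref{tens}) and (\ref{low}), the right side gives an element of the $k$-vector space $\Lambda+\Theta(L\times L')$. As $\Theta$ is additive, (\ref{top}) yields $(x,y)\in L\times L'$. So one of the two approximations can be improved, a contradiction.
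\end{proof}

\begin{proposition}[Henselian rationality]\label{disc}
Let $Y$ be a smooth curve over a Gauss field $B$, and let $w\in Y^\an$ be a point with $\HH(w)/B$ immediate. Then $w$ has a single preimage over the completed algebraic closure of $B$. Moreover, $w$ has a basis of neighborhoods that are open discs over $B$.
\end{proposition}

\begin{proof}
Put $H=\HH(w)$. We may assume $H\ne B$. For $B'/B$ finite, an orthonormal basis shows that the tensor norm on $H\otimes_BB'$ has the same reduction as $B'$. This reduction is a field, so the norm is multiplicative. Hence $w$ has a single preimage $\bar w$, and $\HH(\bar w)$ is the completion of $H\otimes_B\bar B$.

Orthonormal bases also show that the distance of $f\in H$ to $\bar B$ is $\rho(f)$, and that the analog of $\M$ for $\HH(\bar w)$ is $\M\otimes_\kappa\bar\kappa$. In particular $\bar w$ has type 4. By (F3) it lies in a disc, whose coordinate $T$ we scale so that $\rho(T)=1$. Polynomials in $T$ are dense in $\HH(\bar w)$.

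We compute $\M\otimes\bar\kappa$. Let $g$ be a polynomial, with Hasse derivatives $g_j$. A nonzero polynomial has no zeros on the small discs around $\bar w$, and their radii tend to $1$. Taylor expansion on these discs gives $\rho(g)=\max_{j\ge1}|g_j|$. So
$$g\longmapsto P_g=\sum_{j\ge1}\tilde g_j\varepsilon^j$$
embeds $\M\otimes\bar\kappa$ into $\bar\kappa[\varepsilon]$, where the tilde denotes the residue.

If $\rho(g)\le1$ and $i\ge1$, then $|g_i|\le1$, so $\rho(g_i)<1$. This says that $\binom{i+j}{i}\tilde g_{i+j}=0$ for all $i,j\ge1$, that is, $P_g$ is additive. Moreover $P_{\tau g}=P_g^p$ and $P_T=\varepsilon$. Therefore $\M\otimes\bar\kappa$ is free of rank one over $\bar\kappa\{\tau\}$.

We claim that any two nonzero $f,g\in\M$ lie in a cyclic submodule. By counting dimensions, the elements $\tau^if,\tau^jg$ are linearly dependent over $\bar\kappa$, hence over $\kappa$. As $\M$ is torsion free, we get a relation as in Lemma \ref{aniso}, after possibly swapping $f$ and $g$. Write $a_m=b_nc^{p^n}$ and replace $g$ by $g+c\tau^{m-n}f$. Either the new $g$ is zero, or the new relation has smaller $m+n$. The claim follows by induction.

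Write the class of $T$ as a $\bar\kappa$-linear combination of elements of $\M$. By the claim these lie in $\kappa\{\tau\}f$ for a single $f$, and then $P_f$ must have degree one. Represent $f$ by a rational function on $Y$. It is a coordinate on the small discs around $\bar w$, so $\HH(f(\bar w))=\HH(\bar w)$. By orthonormal bases again, $\HH(f(w))=H$. Thus $f$ is a local isomorphism at $w$ \cite[3.4.1]{Ber}. Finally, the distances of $f$ to $B$ and to $\bar B$ agree. So the discs with center in $B$ form a basis of neighborhoods of $f(w)$.
\end{proof}

\subsection{Uniformization}

\begin{proposition}\label{lu}
Let $F$ be the function field of a surface over $C$. Let $W$ be a valuation ring of $F$ dominating $\O$, and let $t\in W$ have transcendental residue. Then $W$ dominates a local ring of a toroidal scheme model with function field $F$, and this local ring can be taken to contain $t$.
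\end{proposition}

\begin{proof}
Let $\kappa_W$ be the residue field of $W$.

\emph{The Abhyankar case.} Suppose that $\kappa_W$ has transcendence degree two, or that the value group is larger than $\R$. In the first case, let $z,u$ lift a separating transcendence basis. In the second, let $z$ lift a separating element, and let the value of $u$ generate the value group modulo $\R$. After scaling and possibly inverting $u$, this value is positive and either infinitesimal or infinite.

By (F2), $W$ is unramified, hence essentially \'etale, over $W_0=W\cap C(z,u)$. Now $W_0$ is a filtered union of local rings of the algebras $\O[z,u]$, $\O[z,u,\pi^\epsilon/u]$, or $\O[z,u/\pi^N]$, respectively. We conclude by descending the \'etale algebra to a large enough stage.

\emph{The remaining cases.} Now $W$ has value group $\R$, and $\kappa_W$ has transcendence degree one. Choose $z\in W$ with transcendental residue such that $F/C(z)$ is separable. If $\kappa_W$ is finitely generated, arrange also that it is separable over $\kappa=k(z)$. Let $V$ be the Gauss valuation ring of $C(z)$, let $B$ be the completion of $C(z)$, and let $Y$ be the normal projective $C(z)$-curve with function field $F$. Then $W$ defines a point $w$ in the smooth locus of $Y_B^\an$, whose preimages $\bar w$ over $\bar B$ have type 1 or 4.

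There are functions $h\in F$ for which the connected component $Z$ of $\{|h|\le1\}$ containing $w$ is an arbitrarily small neighborhood of $w$, and is geometrically a disjoint union of closed discs. Indeed, take a nonconstant function $\varphi$ on $Y$. Each small closed disc around $\varphi(\bar w)$ is a connected component of $\{|Q|\le|\pi^\gamma|\}$, where $Q$ is the minimal polynomial over $C(z)$ of one of its centers. Put $h=Q(\varphi)/\pi^\gamma$. As the disc shrinks, the component of its preimage containing $\bar w$ shrinks to $\bar w$, and by (F3) it is eventually a closed disc.

Let $M$ be the normalization of $\P^1_V$ in $F$ via $h$, and let $x$ be the center of $W$ on $M$. By (F1), $M$ is projective over $V$ with reduced special fiber $M_\kappa$. So the canonical reduction $\tilde Z$ of $Z$ is an open neighborhood of $x$ in $M_\kappa$.

Any given $g\in W$ lies in $\O_{M,x}$ once $Z$ is small. To see this, take a monic $P\in V[T]$ with $|P(g)|<1$ at $w$, and shrink $Z$ until this holds on $Z$. Then $g$ lies in every valuation ring dominating the normal ring $\O_{M,x}$. In particular $t\in\O_{M,x}$, and it remains to make $M_\kappa$ regular at $x$.

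\emph{Suppose $\kappa_W/\kappa$ is finite.} Let $B'\subseteq\HH(w)$ be the unramified extension of $B$ with residue field $\kappa_W$. Then $w$ lifts to a point $w'$ of $Y_{B'}^\an$ to which Proposition \ref{disc} applies. For small $Z$, the component of $Z_{B'}$ containing $w'$ lies in a disc over $B'$, is geometrically connected, and has a rational point. Hence it is a closed disc over $B'$. So a connected component of $\tilde Z\otimes_\kappa\kappa_W$ is an affine line, and $\tilde Z$ is regular.

\emph{Suppose $\kappa_W/\kappa$ is infinite.} First, $x$ is unibranch. Indeed, take a finite normal extension $B'/B$ over which $Z$ splits into closed unit discs. The reduction of $Z_{B'}$ is regular, so it maps onto the normalization of $\tilde Z$, invariantly under $\mathrm{Aut}(B'/B)$. This group acts transitively on the points over $x$.

Fix a closed point $y\in Y$, of degree $e$. Shrink $Z$ until
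$$[\kappa(x):\kappa]>e+|\chi(\O_Y)|.$$
Let $N\to M_\kappa$ be the normalization at $x$ alone, which is a homeomorphism. The closure of $y$ in $M$ avoids $x$, and by Stein factorization it meets every connected component of $M_\kappa$. Since $N$ is reduced, $h^0(\O_N)\le e$. Therefore
$$\dim_\kappa(\O_N/\O_{M_\kappa})=\chi(\O_N)-\chi(\O_Y)\le e+|\chi(\O_Y)|.$$
The left side is a multiple of $[\kappa(x):\kappa]$, so it vanishes.
\end{proof}

\begin{theorem}\label{generic}
Let $\X$ be an affine scheme model and let $t$ be a function on it. Some admissible blowup of $\X$ is toroidal at every point where $t$ has transcendental residue.
\end{theorem}

\begin{proof}
We may assume that $\X$ is normal and integral, with function field $F$, and that such points exist. Let $V$ be the Gauss valuation ring of $C(t)$. Consider normal projective $V$-schemes with function field $F$. They all have the same generic fiber, and each has only finitely many nontoroidal points. One of them, $M$, contains $\X\otimes_{\O[t]}V$ as an open subscheme. Finitely generated open ideals on this open subscheme extend to $\X$, so it suffices to find a toroidal admissible blowup of $M$.

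By Proposition \ref{lu} and the quasicompactness of the Riemann--Zariski space, there are such schemes $M_1,\ldots,M_r$ with the following property: each valuation ring of $F$ dominating $V$ is centered in the toroidal locus $U_j$ of some $M_j$. Let $M^{(0)}$ be a normal admissible blowup of $M$ that dominates all the $M_j$.

Suppose $M^{(j-1)}$ is constructed. By Proposition \ref{fact}(1) and Lemma \ref{dom}, there is an ideal on $M_j$, supported at finitely many points of $U_j$, whose blowup is toroidal and dominates $M^{(j-1)}$ over $U_j$. Let $M^{(j)}$ be the normalized blowup of $M^{(j-1)}$ along this ideal. It is toroidal over $U_j$, and agrees with $M^{(j-1)}$ over the complement of $U_j$. By induction it is toroidal over each of $U_1,\ldots,U_j$. So $M^{(r)}$ is toroidal.
\end{proof}

\section{Patching}

In this section $C$ is again arbitrary. We first extend blowups from a curve point to its closure. For a node, $\Q$-linear independence in $\Gamma$ gets in the way, which leads to the following notion.

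\begin{definition}[Balanced subdivisions]
The \emph{subdivision} of a node of width $a$ at a finite set $S\subseteq(0,a)\cap\Gamma$ is the blowup of the ideals $(u,\pi^s)$ for $s\in S$. It is \emph{balanced} if $\sum_{s\in S}c_ss\in\Q a$ for some positive rational numbers $c_s$.
\end{definition}

\begin{lemma}\label{ext}
Let $\Y$ be a toroidal model, and let $x$ be a curve point with closure $D$. An elementary blowup at $x$ if $x$ is regular, or a balanced subdivision of $x$ if it is a node, extends to a toroidal modification of $\Y$ that is an isomorphism outside $D$.
\end{lemma}

\begin{proof}
\emph{Suppose $x$ is a node.} Away from the corners, $u$ is determined along $D$ up to a unit, so the subdivision is well defined there.

Since $S$ is balanced, there is a concave piecewise linear function $\phi$ on $[0,a]$ with integer slopes, vanishing at both ends and breaking exactly at $S$. Indeed, if the slope drops by $c_s$ at $s$, then the initial slope is $\sum c_s(a-s)/a\in\Q$, and we can clear denominators.

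At a corner on $D$, take a chart $A_\Delta$, and let $e$ be the edge corresponding to $D$. For each edge $e'$, let $\ell_{e'}$ be a nonconstant monomial of $A_\Delta$ whose affine function vanishes on $e'$. Extend the linear pieces of $\phi$ from $e$ to affine functions with integer slopes, and make them nonnegative on $\Delta$ by adding multiples of $\ell_e$. Take the ideal generated by the resulting monomials and by high powers of the $\ell_{e'}$ with $e'\ne e$. It is permissible and supported on $D$. The minimum of its generators on $e$ is $\phi$. So its normalized blowup extends the subdivision across the corner.

\emph{Suppose $x$ is regular}, lying on the component $E$. At a closed point $y\in E$ we have the following permissible ideals supported at $y$.
\begin{itemize}
\item At a smooth point, with chart $\O[u_1,u_2]$ centered at $y$, take $(u_1,u_2,\pi^\epsilon)$.
\item On a double curve, with chart $\O[s,s',u_0]/(ss'-\pi^a)$ centered at $y$, take $(s,s',u_0,\pi^\epsilon)$.
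\item At a corner, lift any monomial ideal of $E$ primary to $y$, and add high powers of all the $\ell_{e'}$.
\end{itemize}
The first two induce the blowup of $y$ on $E$. The third induces any toric modification of $E$ at $y$. In all cases the exceptional curves of $E$ become double curves. By embedded resolution of curves on surfaces, we may therefore assume that $D$ is smooth, avoids the corners, and is transversal to the double curves.

The given ideal $I=(u,\pi^b)$, extended by the unit ideal off $D$, is defined and permissible outside finitely many points $y\in D$. After blowing these up once more, each has a chart $\O[s,s',u_0]/(ss'-\pi^a)$ in which $D=\{s'=u_0=0\}$.

Shrink this chart to a small affine neighborhood of $y$. Where $s$ is invertible, $I/(\pi^b)$ is locally principal and the image of $I$ in the special fiber is $(u_0)$. So there
$$I=(u_0+\pi^\delta g/s^n,\ \pi^b)$$
for some $\delta>0$, $n\ge0$, and regular function $g$. Blow up $(s,s',u_0,\pi^\epsilon)$, with $2\epsilon\le a$ and $(n+1)\epsilon<\delta$. Near the strict transform of $D$ we get the chart $\O[s,\pi^\epsilon/s,u_0/s]$. The function
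$$u_1=u_0/s+\pi^\delta g/s^{n+1}$$
is regular there and congruent to $u_0/s$ modulo $\m$, so it can replace $u_0/s$ in the chart. Thus $(u_1,\pi^b)$ is a permissible extension of $I$. We finish by Lemma \ref{perm}.
\end{proof}

\begin{proposition}\label{patch}
A model that is covered by resolvable open subsets is resolvable.
\end{proposition}

\begin{proof}
By induction, we may assume $\X=\U_1\cup\U_2$, with toroidal modifications $\Y_i\to\U_i$. Over the generic points of $\U_1\cap\U_2$ both are the normalization. So they agree near all but finitely many curve points of $\U_1\cap\U_2$. Let $x$ be one of the exceptions.

By Proposition \ref{fact}(1) and Lemma \ref{dom}, there is a toroidal $\ZZ$ over a neighborhood of $x$ that dominates both $\Y_i$. By Proposition \ref{fact}(2), it is obtained from each $\Y_i$ by elementary blowups. Regroup these so that every node of $\Y_i$ over $x$, and every node created by blowing up a regular point, is subdivided in a single step. The skeleta of these nodes, for $i=1,2$, form a finite list of segments. Each segment is a union of skeleta of nodes of $\ZZ$.

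Let $\Gamma_0$ be the $\Q$-span of the widths of the nodes of $\ZZ$ over $x$, and let $(e_j)$ be a basis of it. For each segment $[0,a]$ in the list, subdivide $\ZZ$ further at the points $a/2\pm e_j/n$, with $n$ large. The set $S$ of vertices interior to any segment $[0,a]$ still lies in $\Gamma_0$, so $\sum_{s\in S}s=\sum q_je_j$ with $q_j\in\Q$. Give each $s$ the weight $1$, and add $n|q_j|$ to the weight of $a/2-\operatorname{sgn}(q_j)e_j/n$ whenever $q_j\ne0$. The weighted sum lies in $\Q a$. So all the subdivisions are now balanced.

By Lemma \ref{ext}, we can replace each $\Y_i$ by a toroidal modification that equals $\ZZ$ over a neighborhood of $x$. This changes nothing over the other curve points of $\X$.

After doing this for every exceptional $x$, the $\Y_i$ agree over the complement in $\U_1\cap\U_2$ of a finite set $\Sigma$ of closed points. Glue $\Y_1$ to the restriction of $\Y_2$ to $\U_2\setminus\Sigma$.
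\end{proof}

\section{Semistable reduction}

\subsection{Thin annuli}\label{ann}
Theorem \ref{generic} treats all but finitely many residue classes of the $t$-line. We now enter one of the remaining classes for a short distance.

\begin{proposition}\label{collar}
In Situation \ref{big}, let $\X$ be an affine scheme model and let $t$ be a function on it. For all small $\epsilon>0$, there is an open neighborhood of $\{t=0\}$ in $\spec\O[t,\pi^\epsilon/t]$ over which the base change of $\X$ is resolvable.
\end{proposition}

\begin{proof}
Normalize $\X$, pass to a connected component, and perform the blowup of Theorem \ref{generic}. Let $V$ be the union, as $\epsilon\to0$, of the local rings of $\O[t,\pi^\epsilon/t]$ at the singular point of the special fiber. It is a valuation ring with
$$t\m V=\m V,\qquad V/\m V=k[t]_{(t)},$$
and $V[1/t]$ is the Gauss valuation ring. Let $G$ be the base change of $\X$ to $V$, and put $N=G\otimes_\O k$. Then $N$ is flat over $k[t]_{(t)}$, and $N[1/t]$ is a curve whose components are regular and cross at nodes.

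\emph{Step 1: improving $N$.} Resolve each irreducible component of $N$ by normalizations and blowups of points over $t=0$. We obtain regular surfaces $E_i$, projective over $N$. We can arrange that the closures of the nodes in $E_i$ are regular, are disjoint, and form a strict normal crossings divisor together with the reduced fiber over $t=0$. Each $E_i$ has a $\Q$-divisor $D_i$, supported over $t=0$, that is ample over $N$.

A node has the same closure $P$ in the two surfaces containing it, namely the normalization of its closure in $N$. We can make the two restrictions $D_i|_P$ equal, as follows. Blow up a point $y\in P$ on $E_i$, then the point where $P$ meets the exceptional curve, and so on, $n$ times. From the pullback of $D_i$, subtract $\epsilon_l$ times the total transform of the $l$-th exceptional curve, where $\epsilon_1>\cdots>\epsilon_n>0$ are rational. The result is ample over $N$ if $\epsilon_1$ is below a bound independent of $n$. The multiplicity of $D_i|_P$ at $y$ drops by $\sum\epsilon_l$, which can be any positive rational number.

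Now glue the $E_i$ along the curves $P$ \cite[5.4]{Fer}, obtaining $N'$. A multiple of the $D_i$ glues to a Cartier divisor that is ample over $N$ and supported over $t=0$. So $N'$ is the blowup of $N$ along an ideal containing a power of $t$. The preimage of this ideal in $\O_G$ is finitely generated and open, since every power of $t$ divides $\m$. Its blowup is flat over $V$. The reduction of that blowup modulo $\m$ thus has no $t$-torsion, and so equals $N'$. We replace $G$ by this blowup, and so assume $N=N'$.

\emph{Step 2: charts on $G$.} Let $y\in N$ be a closed point over $t=0$, and put $A=\O_{G,y}$. Note that $\m A=\m A[1/t]$. Hence this ideal lies in the Jacobson radical of $A[1/t]$. Also, an element of $A[1/t]$ lies in $A$ as soon as its reduction lies in $\O_{N,y}$.

Suppose $y$ lies on only one $E_i$. Lift regular parameters to $s_1,s_2\in A$, such that modulo $\m$ the function $t$ is a unit times $s=s_1^{m_1}s_2^{m_2}$. Since $\m A=t\m A$, the same holds in $A$. Put
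$$\Lambda_\epsilon=\O[s_1,s_2,\pi^\epsilon/s].$$

Suppose $y$ lies on a curve $P\subseteq E_1\cap E_2$. Choose $s\in A$ that restricts on both surfaces to an equation of the reduced fiber over $t=0$. As before, $t$ is a unit times a power of $s$.

At the generic point of $P$ we have an equation $u_0v_0=\pi^a$, with $u_0\ne0$ on $E_1$. Consider the invertible ideal of $A[1/t]$ that is $(u_0)$ at this point, the unit ideal on the rest of $E_1$, and $(\pi^a)$ on the rest of $E_2$. The ring $\O_{N,y}[1/t]$ is a fiber product of two factorial rings over the function field of $P$, and their units map onto the units of that field. So its Picard group vanishes. By Nakayama's lemma, our ideal has a generator $u$. Put $v=\pi^a/u$.

After multiplying $u$ and $v$ by powers of $s$, they reduce to equations of $P$ on $E_1$ and $E_2$ respectively, and to zero on the other surface. Then $u,v\in A$, we have $uv=\pi^as^n$ for some $n\in\Z$, and $s,u,v$ generate the maximal ideal of $\O_{N,y}$. Put
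$$\Lambda_\epsilon=\O[s,u,v,\pi^\epsilon/s].$$

In both cases $\Lambda_\epsilon$ is a toric algebra or a polynomial ring over one. Put $\Lambda=\bigcup_\epsilon\Lambda_\epsilon\subseteq A$. This ring is normal. Indeed, $\Lambda[1/s]$ is normal, $\Lambda$ contains $\m\Lambda[1/s]$, and the quotient $k[s_1,s_2]$ or $k[s,u,v]/(uv)$ is integrally closed in its localization at $s$. Since $V$ is a localization of $\O[t,\m/t]$, the ring $A$ is essentially of finite type over $\Lambda$. It is unramified by our choice of coordinates. By (F4) it is essentially \'etale.

\emph{Step 3: spreading out.} The blowup of Step 1 comes from an admissible blowup over a neighborhood of the singular point of some $\spec\O[t,\pi^{\epsilon_0}/t]$. Let $\X_\epsilon$ be its normalized base change, for $\epsilon\le\epsilon_0$. By finite presentation, the \'etale map of Step 2 descends to an \'etale map from an open subset of some $\X_\epsilon$ to the normalization of $\spec\Lambda_\epsilon$, where in the second case we replace $\pi^\epsilon/s$ by $\pi^\epsilon/s^m$, with $t/s^m$ a unit. This chart persists on the preimage for smaller $\epsilon$, since on both sides one adjoins $\pi^\epsilon/t$ and normalizes.

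The points of $N$ with $t\ne0$ already have charts. By quasicompactness, finitely many charts cover $N$. Hence they cover the special fiber of $\X_\epsilon$ over a neighborhood of the singular point, for some $\epsilon$. For smaller $\epsilon$, the whole locus $\{t=0\}$ maps to that singular point.
\end{proof}

\subsection{Constructing models}

\begin{theorem}\label{main}
For every $C$, every model over $\O$ is resolvable.
\end{theorem}

\begin{proof}
We may work with formal models. The generic fiber is covered by finitely many affinoids that are \'etale over the unit polydisc. By Raynaud's theorem \cite{BL}, they come from open subsets of a modification. Such affinoids are algebraizable over the polydisc \cite[1.7.3]{Hub}. By Proposition \ref{patch}, we may therefore assume that $\X=\spec A$ is a scheme model over $\O[t,s]$ whose generic fiber is \'etale over $\A^2_C$.

\emph{Suppose first that we are in Situation \ref{big}.} For a closed subdisc $D=\{\nu(t-a)\ge\gamma\}$ of the unit disc, put $t_D=(t-a)/\pi^\gamma$. Call $D$ \emph{good} if $\spec A[t_D]$ is resolvable, and \emph{bad} otherwise. We prove three claims.

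(1) \emph{All small discs around a point $a\in\O$ are good.} Let $X_a$ be the affinoid fiber over $a$. By Kiehl's tubular neighborhood theorem \cite[1.18]{Kie}, the preimage of a small $D$ is $X_a\times D$. So the normalized completion of $A[t_D]$ is $\O^\circ(X_a)\langle t_D\rangle$. The normalized fiber of $\X$ over $a$ has a stable modification, whose dualizing sheaf is relatively ample \cite[Theorems 1.1 and 1.5]{TemSt}. This sheaf is trivialized by $\mathrm{d}s$ on the generic fiber, so the stable modification is an admissible blowup. Blow up its nodes to make it strictly semistable, and take the product with $\A^1$.

(2) \emph{A bad disc contains a strictly smaller bad disc.} Apply Proposition \ref{collar} to $A[t_D]$ and $t_D$. The resulting open set misses only finitely many residue classes of $D$. Apply the proposition also to $t_D-c$, for one $c$ in each of these classes. Blow up the $t_D$-line along $(t_D,\pi^\epsilon)$ and all the $(t_D-c,\pi^\epsilon)$, for small $\epsilon$. The result is covered by open sets over which $\X$ is resolvable, together with the affine lines of finitely many smaller discs. By Proposition \ref{patch}, one of these discs is bad.

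(3) \emph{If $D$ is good and is not the unit disc, then all slightly larger discs are good.} The disc with coordinate $\pi^\epsilon t_D$ has a model covered by $\spec\O[t_D]$ and $\spec\O[t',\pi^\epsilon/t']$, where $t'=1/t_D$. Apply Proposition \ref{collar} to $A[t']$ and $t'$. The points that it misses have $t'\ne0$, so they lie in $\spec\O[t_D]$. We conclude by Proposition \ref{patch}.

Now consider a chain of bad discs. By spherical completeness, its intersection is a point or a closed disc. By (1) it is not a point, and by (3) it is bad. So if there were a bad disc, Zorn's lemma would give a minimal one, contradicting (2). Hence the unit disc is good, which is what we want.

\emph{Now let $C$ be arbitrary.} Choose an extension $C'$ as in Situation \ref{big}, with valuation ring $\O'$, and a toroidal modification of $\X_{\O'}$. This modification is assembled from finitely many projective morphisms of flat schemes. Each is an isomorphism after inverting $\pi$, and has a relatively ample line bundle that is trivialized after inverting $\pi$.

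These data, together with finitely many charts covering the locus $\pi=0$, descend to a finitely generated $\O$-subalgebra $T\subseteq\O'$. After enlarging $T$, all the schemes are flat over $T$. We can also assume that the toric algebras descend to flat $T$-algebras with geometrically reduced fibers, which are generated by monomials with coefficients in $T[1/\pi]^\times$ and become Laurent polynomial rings after inverting $\pi$.

Since $T$ is flat of finite type with $T/\m T\ne0$, and $C$ is algebraically closed, there is an $\O$-algebra map $T\to\O$. Base change along it gives a modification of $\X$ covered by \'etale maps to polynomial rings over toric algebras. These have reduced special fibers, so they are normal by (F1).
\end{proof}

\begin{theorem}[Semistable reduction]\label{ss}
Let $K$ be a complete discretely valued field of residue characteristic $p>0$. Let $\X$ be a quasicompact admissible formal $\O_K$-scheme, or a flat $\O_K$-scheme of finite type, whose generic fiber is smooth of pure dimension two. There are a finite extension $K'/K$ and a proper morphism $\X'\to\X_{\O_{K'}}$, an isomorphism on generic fibers, such that $\X'$ is strictly semistable over $\O_{K'}$.
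\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the completed algebraic closure $C$ of $K$. The ideals blown up and the charts are given by finitely many data modulo a power of $\pi$, and $\O/\pi^n$ is the union of the rings $\O_{K'}/\pi^n$. So the modification and its charts descend to some $K'$.

The descended model is Zariski locally smooth over normal toric $\O_{K'}$-schemes with reduced special fiber. It is therefore log smooth for the log structure defined by its special fiber. By \cite{KKMS}, in the form given in \cite{Sai}, such a model becomes strictly semistable after a finite extension and a log blowup. That construction only subdivides the fan of the log structure, so it applies equally to formal schemes, and it does not change the generic fiber.
\end{proof}

\section{Poincar\'e duality}

Finally we return to (\ref{dual}). Once the model exists, the argument is the reduction to coherent duality used in \cite{Tang}.

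Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field, and let $C$ be its completed algebraic closure. For a proper semistable formal scheme $\X$, \cite[\S\S4, 5, 7]{CK} constructs a commutative algebra $M=\RG_{\Ainf}(\X)$ with the following properties.
\begin{itemize}
\item $M$ is a perfect complex. Its cohomology groups are Breuil--Kisin--Fargues modules, and in particular they become free after inverting $p$.
\item $M/\tilde\xi$ has a finite multiplicative filtration with graded pieces $\RG(\X_\O,\Omega^i_{\log})\{-i\}[-i]$.
\item The base change of $M$ to $W(k)$ is log crystalline cohomology, compatibly with Frobenius.
\end{itemize}

\begin{theorem}\label{pd}
Let $X$ be a smooth proper rigid surface over $K$. After a finite extension of $K$, it has a proper strictly semistable model $\X$. For any such model, the cup product gives a Frobenius equivariant isomorphism
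$$\RG_{\Ainf}(\X)^\vee\cong\RG_{\Ainf}(\X)\{2\}[4].$$
\end{theorem}

\begin{proof}
The model exists by Theorem \ref{ss}, and it is proper because $X$ is. We may assume that $X$ is geometrically connected.

The sheaf $\Omega^2_{\log}$ is dualizing, and the special fiber is connected and reduced. So $H^2(\X_\O,\Omega^2_{\log})\cong\O$. Hence $M$ lives in degrees at most $4$, and $H^4(M)/\tilde\xi$ is free of rank one over $\O$. By Nakayama's lemma $H^4(M)$ is cyclic. It is nonzero and free after inverting $p$, so it is free of rank one. Frobenius has slope $2$ on top log crystalline cohomology \cite{Hyo}. By the classification of Breuil--Kisin--Fargues modules \cite[Theorem 4.28]{BMS}, it follows that $H^4(M)\cong\Ainf\{-2\}$.

The cup product now gives a Frobenius equivariant pairing
$$M\otimes M\to M\to H^4(M)[-4]\cong\Ainf\{-2\}[-4].$$
Modulo $\tilde\xi$ it is a filtered pairing, whose graded pieces are the Serre duality pairings between $\RG(\Omega^i_{\log})$ and $\RG(\Omega^{2-i}_{\log})$. These are perfect. Since $M$ is a perfect complex, so is the pairing.
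\end{proof}

\end{document}
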